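\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,enumerate,mathtools}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\W}{\mathcal W}
\newcommand{\db}{\bar\partial}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheoremstyle{break}{}{}{\itshape}{}{\bfseries}{.}{\newline}{}
\theoremstyle{break}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\title{Complex sine-Gordon vortices and $\mathrm{U}(1,2)$ self-duality solutions}
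\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the vortices of the complex sine-Gordon II equation, an integrable counterpart of the planar Ginzburg--Landau equation. An entire solution has finite potential energy exactly when its modulus tends to one at infinity. The solutions of this kind of degree $q\neq0$, taken modulo a constant phase, are parametrized by $\C^{|q|}$, and their squared moduli are explicit rational functions. For the proof we rewrite the equation as a self-duality equation for a Hermitian metric of signature $(1,2)$, flip the signature along an eigenline of the Higgs field, and iterate the associated twist. A maximum principle shows that the iteration continues until the eigenline becomes lightlike everywhere. Finite energy forces this to happen after $|q|$ steps, and the last step can be integrated.
\end{abstract}

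\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Planar vortices are among the most studied solutions of nonlinear elliptic systems, but it is rarely possible to list all of them. The basic example is the Ginzburg--Landau equation $-\Delta u=u(1-|u|^2)$. Brezis, Merle and Rivi\`ere \cite{BMR} showed that the potential energy $\int(1-|u|^2)^2$ of an entire solution, if finite, equals $2\pi q^2$, where $q$ is the degree at infinity. Mironescu \cite{Mir} proved that such solutions are radial when $q=\pm1$. Brezis asked whether radial symmetry persists in higher degree, and whether $|u|\to1$ implies finite potential energy \cite[Open Problems 2.4 and 2.5]{Bre}. Recently the second question was answered affirmatively \cite{CWYY}, and non-radial solutions of degree $q\in\{8,9\}$ were found \cite{CLWY}.

The Ginzburg--Landau equation has an integrable counterpart, the \emph{complex sine-Gordon II equation} of Sciuto \cite{Sci} and Getmanov \cite{Get},
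\begin{equation}\label{eq:csg}
\Delta\psi+\frac{\bar\psi\,(\psi_x^2+\psi_y^2)}{2-|\psi|^2}+\frac12\,\psi\,(1-|\psi|^2)(2-|\psi|^2)=0,\qquad \psi\colon\R^2\to\C,\quad|\psi|^2<2 .
\end{equation}
It is the Euler--Lagrange equation of
\[
\int_{\R^2}\frac{|d\psi|^2}{1-\frac12|\psi|^2}+\frac12\,(1-|\psi|^2)^2,
\]
so the potential is that of Ginzburg and Landau and only the metric on the target is changed. Barashenkov and Pelinovsky \cite{BP} constructed a radial vortex of \eqref{eq:csg} in every degree from the fifth Painlev\'e equation, see also \cite{OB}. Symmetry breaking was discovered by Chen, Gui, Liu, Yang and Yang \cite{CGLYY}. Among other things, they study the bounded kernel of the linearization at the radial vortex of degree two and find an element in the third Fourier mode. This leaves the problem of determining all vortices of \eqref{eq:csg}. To our knowledge it was open in every non-zero degree.

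In this paper we solve this problem. Put $z=\frac12(x+iy)$, $\partial=\partial_z$ and $\db=\partial_{\bar z}$, so that $\Delta=\partial\db$. For $n\geq1$ and $t=(t_1,t_3,\dots,t_{2n-1})\in\C^n$ define polynomials $p_k(z)$ by
\[
\exp\big(z\xi+t_1\xi+t_3\xi^3+\dots+t_{2n-1}\xi^{2n-1}\big)=\sum_{k\geq0}p_k(z)\,\xi^k,
\]
and set
\begin{equation}\label{eq:tau}
F=\sum_{k=0}^{2n-1}|p_k|^2,\qquad \tau_0=1,\qquad \tau_j=\det\big(\partial^i\db^{\,l}F\big)_{0\leq i,l<j}.
\end{equation}
For $j\leq 2n$ the $\tau_j$ are positive polynomials in $z$ and $\bar z$.

\begin{thm}[Proposition \ref{prop:finite}, Theorems \ref{thm:modulus} and \ref{thm:phase}]\label{thm:A}
For a smooth solution $\psi$ of \eqref{eq:csg} the following are equivalent:
\begin{enumerate}[(i)]
\item $|\psi|\to1$ at infinity,
\item $\int_{\R^2}(1-|\psi|^2)^2\,dx\,dy<\infty$,
\item either $\psi$ is a constant of modulus one, or there are $n\geq1$ and $t\in\C^n$ with
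\begin{equation}\label{eq:modulus}
1-|\psi|^2=\frac{\tau_{n-1}}{\tau_n}.
\end{equation}
\end{enumerate}
In the non-constant case $n$ and $t$ are unique, the degree of $\psi$ at infinity is $\pm n$, and the integral in (ii) equals $4\pi n^2$.
\end{thm}

We call the non-constant solutions with these properties \emph{vortices}. Every value of the parameters occurs.

\begin{thm}[Theorems \ref{thm:phase} and \ref{thm:existence}]\label{thm:B}
Let $q\neq0$ be an integer, $n=|q|$ and $t\in\C^n$. There is a vortex of degree $q$ satisfying \eqref{eq:modulus}, and it is unique up to a constant factor of modulus one. Its phase is obtained by a quadrature from
\begin{equation}\label{eq:current}
(\bar\psi\,\partial\psi-\psi\,\partial\bar\psi)^2=(\partial\kappa)^2-(1-\kappa^2)\,\partial^2\log\tau_n,\qquad\kappa=\frac{\tau_{n-1}}{\tau_n}.
\end{equation}
Hence the vortices of degree $q$, modulo constant phases, are in bijection with $\C^{|q|}$.
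\end{thm}

The parameter $t_1$ is a translation, and $t=0$ gives the radial vortices. Radial symmetry therefore holds in degree $\pm1$ and fails in every degree $|q|\geq2$. The parameter $t_3$ matches the third Fourier mode of \cite{CGLYY}, and the first examples of symmetry breaking are due to that paper. Our contribution is the construction of the full family in all degrees and the proof that there are no other vortices. One consequence is that a vortex whose modulus is an even function must be radial (Corollary \ref{cor:symmetry}).

The method comes from the work of Heller, Schiemanowski and Weiss \cite{HSW} on Hitchin's self-duality equations \cite{Hit} for indefinite Hermitian metrics. They split a rank two bundle into an eigenline of the Higgs field and its orthogonal complement, and change the sign of the metric on one summand. On the associated family of flat connections this is a twist by the gauge transformation $\operatorname{diag}(\lambda,1)$. It exchanges $\mathrm{SU}(2)$ and $\mathrm{SU}(1,1)$ solutions, and it breaks down where the eigenline is lightlike.

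Equation \eqref{eq:csg} is a self-duality equation in rank three, for a metric of signature $(1,2)$ and a Higgs field of rank one (Proposition \ref{prop:gauge}). The squared length of the eigenvector is $1-|\psi|^2$, so the vacuum $|\psi|=1$ is the locus where the eigenline is lightlike. The commutator term has the sign opposite to Hitchin's. Because of this sign the twist produces a solution of the same kind, and it can be repeated. In the flipped metric, which is definite, one finds a maximum principle: after a twist, the new eigenline is either nowhere or everywhere lightlike (Proposition \ref{prop:max}). Each twist lowers the energy by a definite amount, so the second alternative must eventually occur. At that point the self-duality equations reduce to the linear equation $F-\Delta F=|f|^2$ with $f$ holomorphic (Proposition \ref{prop:terminal}), and this is the origin of \eqref{eq:tau}. Running the chain backwards proves existence.

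Several ingredients have precedents. Zero curvature representations of \eqref{eq:csg} are classical, see \cite{Sci,Get,Bra}. A chain of transformations solving the two-dimensional Toda lattice is known for the Ablowitz--Ladik hierarchy \cite{Vek}, which contains the first complex sine-Gordon equation. Our maximum principle is in the spirit of Modica's gradient bound \cite{Mod} and uses the cutoff argument of Cheng and Yau \cite{CY}. Finite mass solutions of Toda systems were classified by Jost and Wang \cite{JW}; we do not use their theorem. The $p_k$ are the polynomials from which Adler and Moser \cite{AM} built their Wronskians. Real valued solutions of \eqref{eq:csg} correspond to the elliptic sine-Gordon equation, whose solutions of finite Morse index were classified by Liu and Wei \cite{LW}.

Equation \eqref{eq:csg} should not be confused with the first complex sine-Gordon equation, whose vortices depend on infinitely many parameters \cite{BSA}. We also stress that our results concern \eqref{eq:csg} only, and make no assertion about the Ginzburg--Landau equation itself.

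\section{Preliminaries}

A \emph{solution} always means a smooth solution of \eqref{eq:csg} on the whole plane. Solutions are real analytic \cite{Mor}. We write $r=(x^2+y^2)^{1/2}$, and integrals are taken with respect to $dx\,dy$. With our normalization $|\partial g|=|dg|$ for real functions $g$.

\subsection{The equation in first order form}
For a smooth map $\psi$ with $|\psi|^2<2$ put
\[
\alpha=\frac{\psi}{\sqrt2},\qquad\mu=1-|\alpha|^2,\qquad\kappa=1-|\psi|^2=2\mu-1,\qquad u_+=\frac{\partial\alpha}{\mu},\qquad u_-=-\frac{\db\alpha}{\mu}.
\]
Then $\partial\log\mu=\alpha\bar u_--\bar\alpha u_+$, and \eqref{eq:csg} reads $\Delta\alpha+\bar\alpha\,\partial\alpha\,\db\alpha/\mu+\kappa\mu\alpha=0$. It is equivalent to either one of the equations
\begin{equation}\label{eq:first}
\db u_+=-(\kappa-|u_+|^2)\,\alpha,\qquad \partial u_-=(\kappa-|u_-|^2)\,\alpha .
\end{equation}
For a solution these give $\db(\bar\alpha u_+)=|u_+|^2-\kappa|\alpha|^2$ and $\db(\alpha\bar u_-)=\kappa|\alpha|^2-|u_-|^2$. With
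\[
S=|u_+|^2+|u_-|^2,\qquad w=\bar\alpha u_++\alpha\bar u_-
\]
we obtain
\begin{equation}\label{eq:ids}
\Delta\log\mu=2\kappa|\alpha|^2-S,\qquad\db w=|u_+|^2-|u_-|^2,\qquad|w|^2+|\partial\log\mu|^2=2|\alpha|^2S .
\end{equation}
The stress tensor $T=\partial\alpha\,\partial\bar\alpha/\mu=-\mu u_+\bar u_-$ satisfies, again by \eqref{eq:first},
\begin{equation}\label{eq:stress}
\db T=\mu\kappa(\alpha\bar u_--\bar\alpha u_+)=\tfrac14\partial(\kappa^2).
\end{equation}

\begin{lemma}\label{lem:kappa}
A solution is either a constant of modulus one or satisfies $0<\kappa\leq1$ everywhere.
\end{lemma}
\begin{proof}
By \eqref{eq:ids} the positive function $Y=\sqrt{2\mu}=\sqrt{1+\kappa}$ satisfies
\[
\Delta Y=\tfrac12Y\big(\Delta\log\mu+\tfrac12|\partial\log\mu|^2\big)\leq Y\big(\kappa|\alpha|^2-\tfrac12\mu S\big).
\]
So $\Delta Y<0$ where $Y<1$. Then $\min(Y,1)$ is a bounded superharmonic function on the plane, hence constant, and the constant must be $1$. Thus $Y\geq1$ and $\Delta(Y-1)\leq C(Y-1)$. By the strong maximum principle $Y>1$ everywhere or $Y\equiv1$. In the latter case $S\equiv0$.
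\end{proof}

\subsection{A family of determinants}
We need the functions \eqref{eq:tau} for more general parameters. Let $N\geq1$ and $t=(t_1,t_2,\dots,t_{N-1})\in\C^{N-1}$, and put
\[
\exp\Big(z\xi+\sum_{l=1}^{N-1}t_l\xi^l\Big)=\sum_{k\geq0}p_k(z)\xi^k,\qquad F_t=\sum_{k=0}^{N-1}|p_k|^2,\qquad\tau_j=\det\big(\partial^i\db^{\,l}F_t\big)_{0\leq i,l<j},
\]
with $\tau_0=1$. Note that $\partial p_k=p_{k-1}$. Every polynomial of degree $N-1$ is a multiple of $p_{N-1}$ for exactly one $t$.

\begin{lemma}\label{lem:tau}
The functions $\tau_j$ have the following properties.
\begin{enumerate}[(i)]
\item $F_t-\Delta F_t=|p_{N-1}|^2$.
\item $\tau_j>0$ for $0\leq j\leq N$, $\tau_N=1$, $\tau_{N+1}=0$, and $\Delta\log\tau_j=\tau_{j+1}\tau_{j-1}/\tau_j^2$ for $1\leq j\leq N$.
\item For $0\le j\leq N$, the top degree part of the polynomial $\tau_j$ is a positive multiple of $|z|^{2j(N-j)}$.
\item For given $N$, the function $\Delta\log\tau_1$ determines $t$.
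\item $\Delta\log\tau_{N-1}=\Delta\log\tau_1$ if and only if $t_l=0$ for all even $l$. In this case $\tau_{N-j}=\tau_j$ for $0\leq j\leq N$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum in (i) telescopes. Let $P=(p_{k-l})_{0\leq k,l<N}$, with $p_k=0$ for $k<0$. This matrix is unipotent, and its columns are the successive derivatives of the first one. So $\tau_j$ is the Gram determinant of the first $j$ columns. This gives (ii), the last formula being the Desnanot--Jacobi identity.

By the Cauchy--Binet formula, $\tau_j$ is the sum of the squared moduli of the minors $\det(p_{\nu_i-i+l})_{1\leq i,l\leq j}$, where $\nu$ runs through the partitions contained in a $j\times(N-j)$ rectangle. Such a minor has degree $|\nu|$ in $z$, and its leading coefficient is the inverse of the product of the hook lengths of $\nu$ \cite[I.3]{Mac}. This proves (iii).

If $\Delta\log F_t=\Delta\log F_{t'}$, then $\log(F_t/F_{t'})$ is harmonic and tends to zero, so $F_t=F_{t'}$. By (i) the polynomials $p_{N-1}$ for $t$ and $t'$ have the same modulus. They have the same leading coefficient, so they agree. This proves (iv).

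By Cramer's rule $\tau_{N-1}$ is the last diagonal entry of $(P^*P)^{-1}$, that is, the squared norm of the last row of $P^{-1}$. The entries of this row are the first $N$ coefficients of $\exp(-z\xi-\sum t_l\xi^l)$. Replacing $\xi$ by $-\xi$ shows that $\tau_{N-1}=F_{t'}$ with $t'_l=(-1)^{l+1}t_l$. Now (iv) gives the first part of (v). The second part follows from $\tau_N=\tau_0$, $\tau_{N-1}=\tau_1$ and the recursion in (ii).
\end{proof}

For $N=2n$ and vanishing even parameters we recover \eqref{eq:tau}, and
\begin{equation}\label{eq:kappasq}
\Delta\log\tau_n=\Big(\frac{\tau_{n-1}}{\tau_n}\Big)^2 .
\end{equation}

\section{Self-duality equations and the twist construction}

\subsection{The gauge-theoretic form of the equation}
Hermitian forms are linear in the first argument. A connection $\nabla$ is unitary for $h$ if $\partial h(X,Y)=h(\nabla_zX,Y)+h(X,\nabla_{\bar z}Y)$.

\begin{defn}\label{def:conf}
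A \emph{configuration} $\E=(E,h,\nabla,s,s')$ consists of a complex vector bundle $E\to\C$ of rank three, a Hermitian metric $h$ with one positive and two negative directions, a unitary connection $\nabla$, and sections $s,s'$ such that
\begin{equation}\label{eq:sd}
h(s,s')=1,\quad\nabla_{\bar z}s=0,\quad\nabla_zs'=0,\quad h(\nabla_zs,s')=0,\quad[\nabla_z,\nabla_{\bar z}]=[\Phi,\Phi^\dagger].
\end{equation}
Here $\Phi=h(\,\cdot\,,s')\,s$ is the \emph{Higgs field} and $\Phi^\dagger=h(\,\cdot\,,s)\,s'$ is its adjoint. We write
\[
H=h(s,s),\qquad H'=h(s',s'),\qquad\rho=HH'=\tr(\Phi\Phi^\dagger).
\]
\end{defn}

The Higgs field is a holomorphic projection onto the eigenline spanned by $s$, and the connections
\begin{equation}\label{eq:family}
\nabla^\lambda=\nabla+\lambda^{-1}\Phi\,dz-\lambda\,\Phi^\dagger d\bar z,\qquad\lambda\in\C^*,
\end{equation}
are flat. An isomorphism of configurations is a parallel isometry respecting both sections.

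The \emph{dual} $\E^\vee$ is the conjugate bundle $\ol E$ with the conjugate metric and the same connection, with $s$ and $s'$ interchanged. Conjugation exchanges $\nabla_z$ with $\nabla_{\bar z}$, and $h(s,\nabla_{\bar z}s')=0$ by \eqref{eq:sd}. So $\E^\vee$ is a configuration. It has the same $\rho$, while $H$ and $H'$ are interchanged.

\begin{prop}\label{prop:gauge}
Every solution $\psi$ defines a configuration with $H=H'=\kappa$. Conversely, let $\E$ be a configuration which is isomorphic to its dual, with $H>0$ and $H\not\equiv1$. Then $H=1-|\psi|^2$ for a solution $\psi$.
\end{prop}
\begin{proof}
For $2\times2$ matrices let $X^\dagger$ be the adjoint with respect to the form $\operatorname{diag}(1,-1)$ on $\C^2$. On $\mathfrak{sl}(2,\C)$ the form $h(X,Y)=\frac12\tr(XY^\dagger)$ has signature $(1,2)$. The map $X\mapsto X^\dagger$ is a real structure, and the unitary connections preserving it are those induced by $\mathrm{SU}(1,1)$-connections on $\C^2$. Take such a connection and a section $v$ with $v^2=1$. Put $s=v$, $s'=v^\dagger$ and $\kappa=h(v,v)$. We have
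\[
[[v,v^\dagger],X]=4\big(h(X,v)\,v-h(X,v^\dagger)\,v^\dagger\big),
\]
so $[\Phi,\Phi^\dagger]=\frac\kappa4\operatorname{ad}[v,v^\dagger]$. Hence \eqref{eq:sd} reduces to the rank two system
\begin{equation}\label{eq:rank2}
\nabla_{\bar z}v=0,\qquad[\nabla_z,\nabla_{\bar z}]=\tfrac\kappa4[v,v^\dagger].
\end{equation}
Write $\nabla_{\bar z}=\db-V$ and $\nabla_z=\partial+V^\dagger$, and suppose that
\begin{equation}\label{eq:v}
v=\begin{pmatrix}1&-2\alpha\\0&-1\end{pmatrix},\qquad\text{so that}\qquad\kappa=1-2|\alpha|^2,\qquad\tfrac14[v,v^\dagger]=\begin{pmatrix}-|\alpha|^2&\alpha\\-\bar\alpha&|\alpha|^2\end{pmatrix}.
\end{equation}
The first equation of \eqref{eq:rank2} forces $V=\begin{psmallmatrix}\theta&-u\\0&-\theta\end{psmallmatrix}$ for some functions $\theta,u$. The system then becomes
\begin{equation}\label{eq:three}
\db\alpha=2\theta\alpha-u,\qquad\partial u=\kappa\alpha-2\bar\theta u,\qquad2\Re\partial\theta=\kappa|\alpha|^2-|u|^2 .
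\end{equation}
The first two equations imply
\begin{equation}\label{eq:ualpha}
\partial(u\bar\alpha)=\kappa|\alpha|^2-|u|^2.
\end{equation}
If $\theta=\frac12u\bar\alpha$, they say that $u=u_-$ and that the second equation of \eqref{eq:first} holds. The third equation of \eqref{eq:three} then follows from \eqref{eq:ualpha}. This proves the first assertion.

For the converse, an isomorphism $\E\to\E^\vee$ is a parallel antilinear map $C\colon E\to E$ with $h(CX,CY)=h(Y,X)$ which interchanges $s$ and $s'$. In particular $H=H'$. At a point where $H\neq1$, the sections $s,s'$ span a non-degenerate plane, on which $C^2=1$. The orthogonal line is preserved by $C$, and an antilinear isometry of a line is an involution. So $C^2=1$ at this point, and everywhere because $C$ is parallel.

An orthonormal frame of the fixed bundle of $C$ now puts us in the situation of \eqref{eq:rank2}, with $v=s$ and $\kappa=H$. The projection $Q=\frac12(1+v)$ of $\C^2$ has $\tr(QQ^\dagger)=\frac12(1+\kappa)>0$. Therefore the lines $\operatorname{im}Q$ and $(\ker Q)^\perp$ are non-null and of the same sign, so the two eigenlines of $v$ have opposite signs. Replacing $v$ by $-v$ if necessary, we may assume that $\operatorname{im}Q$ is positive. An $\mathrm{SU}(1,1)$-gauge transformation then brings $v$ into the form \eqref{eq:v}, with $|\alpha|^2<\frac12$. By \eqref{eq:three} and \eqref{eq:ualpha} we have $\Re\partial(\theta-\frac12u\bar\alpha)=0$. Hence a diagonal gauge transformation, which does not change $u\bar\alpha$, achieves $\theta=\frac12u\bar\alpha$. Now $\psi=\sqrt2\alpha$ is the required solution.
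\end{proof}

\subsection{The signature flip}
Let $\E$ be a configuration with $H>0$, and let $L$ be the eigenline spanned by $s$. Then $h$ is negative definite on $L^\perp$. Following \cite{HSW}, we pass to the positive definite metric $h|_L\oplus(-h|_{L^\perp})$, and denote its adjoints by $*$. Let $\Pi$ be the orthogonal projection onto $L$, and let $\nabla^0$ be the block diagonal part of $\nabla$. The rank two bundle $\W=\Hom(L,L^\perp)$ inherits a positive definite metric $\langle\cdot\,,\cdot\rangle$ and a unitary connection $D$. For $a\in\W$ we have $a^\dagger=-a^*$.

Since $L$ is invariant under $\nabla_{\bar z}$ and $\Phi$ projects onto $L$, there are unique sections $a,b$ of $\W$ with
\begin{equation}\label{eq:blocks}
\nabla=\nabla^0+b\,dz+b^*d\bar z,\qquad\Phi=\Pi+a^*,\qquad s'=H^{-1}(s-as).
\end{equation}
In particular $\rho=1-|a|^2$. We call $(\W,D,a,b,H)$ the \emph{flipped data} of $\E$.

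\begin{lemma}\label{lem:flip}
The flipped data satisfy
\begin{equation}\label{eq:flip}
\begin{gathered}
D_za=b,\qquad D_{\bar z}b=-a,\qquad\partial\log H=-\langle b,a\rangle,\\
[D_z,D_{\bar z}]=\langle\,\cdot\,,a\rangle a-\langle\,\cdot\,,b\rangle b+|a|^2-|b|^2 .
\end{gathered}
\end{equation}
Conversely, every solution of \eqref{eq:flip}, with $\W$ of rank two and $H>0$, comes from a configuration which is unique up to isomorphism.
\end{lemma}
\begin{proof}
On $L$ we have $\nabla^0_{\bar z}s=0$ and $\nabla^0_zs=(\partial\log H)s$, so $\nabla^0_z(s/H)=0$. By \eqref{eq:blocks}, the equation $\nabla_zs'=0$ is equivalent to $D_za=b$. The equation $h(\nabla_zs,s')=0$ is equivalent to $\partial\log H+\langle b,a\rangle=0$. Next,
\[
[\nabla_z,\nabla_{\bar z}]=[\nabla^0_z,\nabla^0_{\bar z}]+(D_{\bar z}b)^*-D_{\bar z}b+[b,b^*],\qquad[\Phi,\Phi^\dagger]=a-a^*+[a,a^*].
\]
These agree if and only if $D_{\bar z}b=-a$ and $[\nabla^0_z,\nabla^0_{\bar z}]$ equals $|b|^2-|a|^2$ on $L$ and $aa^*-bb^*$ on $L^\perp$. This gives \eqref{eq:flip}.

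Conversely, given a solution of \eqref{eq:flip}, let $L$ be the line bundle with a holomorphic frame $s$ of squared norm $H$, with its Chern connection. Its curvature is
\begin{equation}\label{eq:curvL}
-\Delta\log H=\db\langle b,a\rangle=|b|^2-|a|^2 .
\end{equation}
Put $L^\perp=\W\otimes L$, reverse the sign of the metric there, and define $\nabla$ and $s'$ by \eqref{eq:blocks}. The computation above shows that this is a configuration. Every configuration with the given flipped data has this form.
\end{proof}

\subsection{The twist}
\begin{defn}
Let $\E$ be a configuration with $H>0$. Its \emph{twist} is $\hat\E=(E,h,\hat\nabla,\hat s,\hat s')$, where
\[
\hat\nabla=\nabla^0+a^*dz+a\,d\bar z,\qquad\hat s=s+bs,\qquad\hat s'=s/H .
\]
\end{defn}
The new Higgs field is $\hat\Phi=\Pi+b$. Thus the off-diagonal parts of the connection and of the Higgs field trade places. The family \eqref{eq:family} of $\hat\E$ is obtained from that of $\E$ by the gauge transformation which is $\lambda^{-1}$ on $L$ and $1$ on $L^\perp$, as in \cite{HSW}.

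\begin{prop}\label{prop:twist}
The twist $\hat\E$ is a configuration, and
\begin{equation}\label{eq:twist}
\hat H'=1/H,\qquad\hat\rho=1-|b|^2,\qquad\hat H=\hat\rho H,\qquad\Delta\log H=\hat\rho-\rho .
\end{equation}
On isomorphism classes, the twist is a bijection from the configurations with $H>0$ to those with $H'>0$. Its inverse sends $\E$ to the dual of the twist of $\E^\vee$.
\end{prop}
\begin{proof}
If $(\W,D,a,b,H)$ solves \eqref{eq:flip}, then so does $(\ol\W,D,-b,a,1/H)$, since conjugation exchanges $D_z$ and $D_{\bar z}$. The configuration which Lemma \ref{lem:flip} associates with these new data is $\hat\E^\vee$. Indeed, its eigenline is $\ol L$ with the frame $s/H$, its Higgs field is $\hat\Phi^\dagger=\Pi-b^*$, and the $z$-component of its connection is $\hat\nabla_{\bar z}=\nabla^0_{\bar z}+a$. So $\hat\E$ is a configuration. The formulas \eqref{eq:twist} follow from the definition and \eqref{eq:curvL}.

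Applying the above operation on flipped data twice gives $(\W,D,-a,-b,H)$, which is isomorphic to the original data. Hence $\E\mapsto\hat\E^\vee$ is an involution on the isomorphism classes with $H>0$. This implies the last two statements.
\end{proof}

\subsection{Lightlike eigenlines}
By \eqref{eq:twist}, the eigenline of $\hat\Phi$ is lightlike exactly where $|b|=1$. The following identity governs this locus.

\begin{lemma}\label{lem:bochner}
For a solution of \eqref{eq:flip} put $\sigma=|b|^2-1$, $\zeta=\langle b,a\rangle$ and $c=D_zb-\zeta b$. Then
\begin{equation}\label{eq:bochner}
\Delta\sigma=|c|^2+2\Re(\bar\zeta\,\partial\sigma)+\big(2|b|^2-|a|^2-|\zeta|^2\big)\,\sigma .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:flip} we have $\db\zeta=|b|^2-|a|^2$ and
\[
D_{\bar z}D_zb=-b-[D_z,D_{\bar z}]b=-b-\zeta a+(2|b|^2-|a|^2)b,\qquad D_{\bar z}(\zeta b)=(|b|^2-|a|^2)b-\zeta a .
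\]
Hence $D_{\bar z}c=\sigma b$. Moreover $\partial\sigma=\langle D_zb,b\rangle-\zeta=\langle c,b\rangle+\sigma\zeta$. Applying $\db$ gives
\[
\Delta\sigma=\sigma|b|^2+|c|^2+\bar\zeta\langle c,b\rangle+\zeta\,\db\sigma+\sigma(|b|^2-|a|^2).
\]
It remains to substitute $\langle c,b\rangle=\partial\sigma-\sigma\zeta$.
\end{proof}

We call a configuration with $H>0$ \emph{terminal} if $\hat\rho\equiv0$, that is, if the eigenline of its twist is lightlike everywhere.

\begin{prop}\label{prop:terminal}
The map $\E\mapsto F=1/H$ is a bijection between the isomorphism classes of terminal configurations and the smooth positive functions $F$ such that
\begin{equation}\label{eq:linear}
F-\Delta F=|f|^2
\end{equation}
for some entire function $f$. For a terminal configuration $\rho=\Delta\log F$.
\end{prop}
\begin{proof}
Let $\E$ be terminal. Then $\zeta=\partial\log F$ by \eqref{eq:flip}, and $\db\zeta=\Delta\log F=\rho=1-|a|^2$ by \eqref{eq:twist}. Since $\sigma\equiv0$, Lemma \ref{lem:bochner} gives $D_zb=\zeta b$. Complete $e_1=b$ to a unitary frame $e_1,e_2$ of $\W$. As $D$ is unitary and $D_{\bar z}b=-a$, there are functions $\beta,\theta$ with
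\begin{equation}\label{eq:frame}
a=\bar\zeta e_1+\bar\beta e_2,\quad D_ze_1=\zeta e_1,\quad D_{\bar z}e_1=-a,\quad D_ze_2=\beta e_1+\theta e_2,\quad D_{\bar z}e_2=-\bar\theta e_2 .
\end{equation}
The trace of the curvature equation in \eqref{eq:flip} reads $-2\Re\db(\zeta+\theta)=-3\,\db\zeta$. So $\Re\db(\theta-\frac12\zeta)=0$, and after changing the phase of $e_2$ we have $\theta=\frac12\zeta$. The two components of $D_za=b$ are now
\begin{equation}\label{eq:components}
\partial\bar\beta+\tfrac12\zeta\bar\beta=0,\qquad\partial\bar\zeta+|\zeta|^2+|\beta|^2=1 .
\end{equation}
The first says that $f=\beta\sqrt F$ is holomorphic, and then the second is \eqref{eq:linear}. The function $F$ determines $f$ up to a constant phase, which can be absorbed into $e_2$. So $F$ determines the flipped data, and hence $\E$, up to isomorphism.

Conversely, let $F$ and $f$ be given. Put $H=1/F$, $\zeta=\partial\log F$, $\theta=\frac12\zeta$, $\beta=f/\sqrt F$ and $b=e_1$, and define $a$ and $D$ by \eqref{eq:frame}. Then \eqref{eq:components} holds, so the first line of \eqref{eq:flip} is satisfied and $\db\zeta=1-|a|^2$. It follows that
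\[
[D_z,D_{\bar z}]b=-D_za-D_{\bar z}(\zeta b)=\zeta a-b+(|a|^2-1)b .
\]
Thus the two sides of the curvature equation agree on $e_1$. They are Hermitian and have the same trace, so they are equal. Lemma \ref{lem:flip} now provides the configuration.
\end{proof}

\section{Analytic estimates}

\subsection{A maximum principle for the eigenline}
\begin{prop}\label{prop:max}
Let $\E$ be a configuration with $H>0$ and $\rho\geq0$. Then either $0<\hat\rho\leq1$ everywhere, or $\E$ is terminal.
\end{prop}
\begin{proof}
The hypothesis means $|a|\leq1$, and $\hat\rho=-\sigma$. We first show that $\sigma\leq0$. Since $|\zeta|\leq|b|$, identity \eqref{eq:bochner} gives
\begin{equation}\label{eq:KO}
\Delta\sigma\geq\sigma^2-2\sqrt{1+\sigma}\,|d\sigma|\qquad\text{on }\{\sigma>0\}.
\end{equation}
Suppose that $\sigma$ is positive at some point, which we take to be the origin. For $R\geq1$ let $\eta=R^2-r^2$, and let $M>0$ be the maximum of $\eta^2\sigma$ on the disc $r\leq R$. At a maximum point
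\[
\frac{|d\sigma|}{\sigma}=\frac{4r}{\eta},\qquad\frac{\Delta\sigma}{\sigma}=\Delta\log\sigma+\frac{|d\sigma|^2}{\sigma^2}\leq\frac{8R^2+16r^2}{\eta^2}.
\]
Multiplying \eqref{eq:KO} by $\eta^2/\sigma$ we find
\[
M\leq24R^2+8R\sqrt{\eta^2+M}\leq24R^2+8R^3+8R\sqrt M .
\]
Hence $R^4\sigma(0)\leq M\leq CR^3$, which is absurd for large $R$.

So $\sigma\leq0$. Now \eqref{eq:bochner} gives $\Delta\sigma-2\Re(\bar\zeta\,\partial\sigma)-2\sigma\geq0$. By the strong maximum principle $\sigma<0$ everywhere or $\sigma\equiv0$.
\end{proof}

\begin{cor}\label{cor:gradient}
Every solution satisfies $2\mu S\leq\kappa$, that is,
\[
|d\psi|^2\leq\tfrac14(1-|\psi|^2)(2-|\psi|^2).
\]
In particular $|w|^2\leq S\leq\kappa$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:kappa} we may assume $\kappa>0$. From \eqref{eq:ids} we get
\begin{equation}\label{eq:Dkappa}
\Delta\kappa=2\mu\big(2\kappa|\alpha|^2-S+|\partial\log\mu|^2\big).
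\end{equation}
Apply Proposition \ref{prop:max} to the configuration of $\psi$. Using \eqref{eq:twist}, $2\mu-\kappa=1$ and $4\mu|\alpha|^2=1-\kappa^2$, we obtain
\[
0\leq\hat\rho=\Delta\log\kappa+\kappa^2=1-\frac{2\mu}{\kappa^2}\big(\kappa S+|\partial\log\mu|^2\big).
\]
So $2\mu S\leq\kappa$. Finally $|d\psi|^2=\mu^2S$ and $2|\alpha|^2\leq1\leq2\mu$.
\end{proof}

\subsection{Finiteness of the potential energy}
The next statement is the analogue for \eqref{eq:csg} of the theorem of \cite{CWYY}.

\begin{prop}\label{prop:finite}
If $\psi$ is a solution with $|\psi|\to1$ at infinity, then $\int\kappa^2<\infty$.
\end{prop}
\begin{proof}
We may assume $\kappa>0$. By Corollary \ref{cor:gradient} and interior elliptic estimates, all derivatives of $\psi$ are bounded, and $w\to0$ at infinity. Outside a compact set write $\kappa=\sin\gamma$ with $0<\gamma<\frac\pi4$. Eliminating $S$ from \eqref{eq:Dkappa} by means of \eqref{eq:ids} gives
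\[
\Delta\kappa=\kappa(1-\kappa^2)-\frac{1+\kappa}{1-\kappa}|w|^2-\frac{\kappa\,|d\kappa|^2}{1-\kappa^2}.
\]
Hence, outside a compact set,
\begin{equation}\label{eq:far}
\Delta\gamma=\sin\gamma\cos\gamma-\frac{1+\sin\gamma}{(1-\sin\gamma)\cos\gamma}\,|w|^2,\qquad|\alpha|^2\,\db w=-\Re(\bar w\,\partial\log\mu),
\end{equation}
where the second equation is a form of the second identity in \eqref{eq:ids}. Extend $\gamma$ to a smooth non-negative function on the plane and put $V=d\gamma$. Let $\varepsilon>0$ be a small absolute constant, fixed below. Since $\gamma$ and $w$ tend to zero, \eqref{eq:far} and its derivative show that
\begin{gather}
|(1-\Delta)\gamma|\leq\varepsilon\gamma+C|w|^2+g,\label{eq:i1}\\
|(1-\Delta)V|\leq\varepsilon(|V|+|dw|)+g,\qquad|\db w|\leq\varepsilon|V|+g,\label{eq:i2}
\end{gather}
for a bounded, compactly supported function $g\ge0$ depending on $\varepsilon$. Let $K=(1-\Delta)^{-1}$. This is convolution with a positive kernel of integral one which decays exponentially, and it inverts $1-\Delta$ on bounded functions.

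\emph{Step 1: $V,dw\in L^2$.} For $R\geq1$ let $\eta=(1+r^2/R^2)^{-1}$. Then $\eta(X)\leq2(1+|X-Y|^2)\eta(Y)$, so $\|\eta K\varphi\|_2\leq C\|\eta\varphi\|_2$ with $C$ independent of $R$. Also $\|d(\eta w)\|_2=\|\db(\eta w)\|_2$, and $\|d\eta\|_2$ does not depend on $R$. Therefore \eqref{eq:i2} yields
\[
\|\eta V\|_2+\|\eta\,dw\|_2\leq C\varepsilon\big(\|\eta V\|_2+\|\eta\,dw\|_2\big)+C\|g\|_2+C\sup|w| .
\]
The left side is finite, because $V$ and $dw$ are bounded. If $C\varepsilon\leq\frac12$, it is bounded independently of $R$, and we let $R\to\infty$.

\emph{Step 2: $w\in L^4$.} Since $dw\in L^2$, we have $\partial w=\mathcal B(\db w)$, where $\mathcal B$ is the Beurling transform. The operators $\mathcal B$ and $K$ are bounded on $L^2$ and on $L^{4/3}$ \cite{Ste}. The inequalities \eqref{eq:i2} can be written as real-linear equations with measurable coefficients of size $O(\varepsilon)$ and with bounded, compactly supported inhomogeneous terms. So the pair $Z=(V,\db w)\in L^2$ solves an equation $Z=\mathcal AZ+Z_0$ with $Z_0\in L^2\cap L^{4/3}$. For small $\varepsilon$ the operator $\mathcal A$ has norm at most $\frac12$ on both spaces. Hence $Z=\sum_k\mathcal A^kZ_0\in L^{4/3}$, and so $dw\in L^{4/3}$. Since $w\to0$, the Sobolev inequality gives $w\in L^4$.

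\emph{Step 3.} By \eqref{eq:i1} we have $\gamma\leq\varepsilon K\gamma+K(C|w|^2+g)$. As $\gamma$ is bounded, iteration gives $\gamma\leq\sum_{k\geq0}\varepsilon^kK^{k+1}(C|w|^2+g)$. The right side lies in $L^2$ by Step 2.
\end{proof}

\section{Classification of vortices}

\subsection{The modulus}
\begin{thm}\label{thm:modulus}
Let $\psi$ be a solution with $\int\kappa^2<\infty$ which is not a constant of modulus one. Then $\kappa=\tau_{n-1}/\tau_n$ for some $n\geq1$ and $t=(t_1,t_3,\dots,t_{2n-1})\in\C^n$.
\end{thm}
\begin{proof}
\emph{Step 1: the chain of twists.} Let $\E_0$ be the configuration of $\psi$. By Lemma \ref{lem:kappa} it has $0<H_0=\kappa\leq1$ and $\rho_0=\kappa^2>0$. Suppose that $\E_m$ has been defined, with $H_m>0$ and $\rho_m>0$, and let $\E_{m+1}$ be its twist. By Proposition \ref{prop:max}, either $\rho_{m+1}\equiv0$, in which case we stop, or $0<\rho_{m+1}\leq1$. In the second case $H_{m+1}=\rho_{m+1}H_m$ lies in $(0,1]$, and we continue.

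Put $\rho_{-m}=\rho_m$. By \eqref{eq:twist}, and by $\rho_0=H_0^2$ when $m=0$, we have the Toda equations
\begin{equation}\label{eq:toda}
\Delta\log\rho_m=\rho_{m+1}-2\rho_m+\rho_{m-1}\qquad\text{whenever }\rho_m>0 .
\end{equation}

\emph{Step 2: the chain stops.} Let $M_m=\int\rho_m$. Suppose that $\rho_m>0$ and $M_m<\infty$, and let $\ell(r)$ be the mean of $\log\rho_m$ over the circle of radius $r$. By \eqref{eq:toda} and monotone convergence,
\[
\lim_{r\to\infty}2\pi r\,\ell'(r)=M_{m+1}-2M_m+M_{m-1}\in(-\infty,\infty].
\]
If this limit were larger than $-4\pi$, then $\ell(r)\geq-2\log r-C$ for large $r$. Jensen's inequality would give $M_m\geq2\pi\int_0^\infty e^{\ell(r)}r\,dr=\infty$. Hence
\[
M_{m+1}-2M_m+M_{m-1}\leq-4\pi .
\]
Since $M_0<\infty$ and $M_{-1}=M_1$, induction shows that $M_m\leq M_0-2\pi m^2$ as long as $\E_m$ is defined. So there is an $n\geq1$ with $\rho_n\equiv0$ and $\rho_m>0$ for $|m|<n$.

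\emph{Step 3: the last step.} The configuration $\E_{n-1}$ is terminal. By Proposition \ref{prop:terminal}, the function $F=1/H_{n-1}\geq1$ satisfies $F-\Delta F=|f|^2$ with $f$ entire, and $\Delta\log F=\rho_{n-1}$. Since $\rho_{n-1}\in L^1\cap L^\infty$, the potential
\[
U(X)=\frac1{2\pi}\int_{\R^2}\big(\log|X-Y|-\log(1+|Y|)\big)\rho_{n-1}(Y)\,dY
\]
satisfies $|U|\leq C\log(2+r)$. The function $\log F-U$ is harmonic and bounded below by $-C\log(2+r)$, so it is constant. Thus $F$ grows at most polynomially.

As $\log F$ is subharmonic, $\Delta F\geq0$ and $|f|^2\leq F$. So $f$ is a polynomial. The operator $1-\Delta$ is injective on tempered distributions, and therefore
\[
F=\sum_{k\geq0}|f^{(k)}|^2 .
\]
In particular $f\neq0$. With $N=\deg f+1$, the function $F$ is a constant multiple of $F_t$ for some $t\in\C^{N-1}$. From now on $\tau_j$ refers to this $N$ and $t$.

\emph{Step 4: the symmetry.} We claim that $N\geq2n$ and
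\begin{equation}\label{eq:rhotau}
\rho_{n-j}=\Delta\log\tau_j\qquad\text{for }0\leq j\leq2n .
\end{equation}
The formula holds for $j=0$ and $j=1$. Suppose that it holds up to some $j$ with $1\leq j\leq\min(N,2n-1)$. Then $\tau_{j+1}\tau_{j-1}/\tau_j^2=\rho_{n-j}>0$, so $j+1\leq N$ by Lemma \ref{lem:tau}(ii). Equation \eqref{eq:toda} gives
\[
\rho_{n-j-1}=\Delta\log\frac{\tau_{j+1}\tau_{j-1}}{\tau_j^2}+2\Delta\log\tau_j-\Delta\log\tau_{j-1}=\Delta\log\tau_{j+1},
\]
which proves the claim.

For $j=2n$ we get $\Delta\log\tau_{2n}=\rho_{-n}=0$. So $\tau_{2n+1}=0$ and $N=2n$. For $j=2n-1$ we get $\Delta\log\tau_{2n-1}=\rho_{1-n}=\rho_{n-1}=\Delta\log\tau_1$. By Lemma \ref{lem:tau}(v) the even parameters vanish. Finally $\kappa^2=\rho_0=\Delta\log\tau_n$, and \eqref{eq:kappasq} gives $\kappa=\tau_{n-1}/\tau_n$.
\end{proof}

\subsection{The phase}
\begin{thm}\label{thm:phase}
Let $\psi$ be a solution with $\kappa=\tau_{n-1}/\tau_n$, where $n\geq1$ and $t\in\C^n$. Then $\kappa=O(r^{-2})$ and $\int\kappa^2=4\pi n^2$, and $\kappa$ determines $n$ and $t$. Moreover \eqref{eq:current} holds and $\psi$ has degree $\pm n$. Any solution with the same modulus and the same degree is a constant multiple of $\psi$.
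\end{thm}
\begin{proof}
By Lemma \ref{lem:tau}(iii), the top degree parts of $\tau_n$ and $\tau_{n-1}$ are positive multiples of $|z|^{2n^2}$ and $|z|^{2n^2-2}$. Hence
\begin{equation}\label{eq:asymp}
\kappa=O(r^{-2}),\qquad\partial\kappa=O(r^{-3}),\qquad\partial^2\log\tau_n=-\frac{n^2}{z^2}+O(r^{-3}),
\end{equation}
and $\int\kappa^2=\int\Delta\log\tau_n=4\pi n^2$ by \eqref{eq:kappasq}. So $\kappa$ determines $n$. It also determines $\Delta\log\tau_n=\kappa^2$ and $\Delta\log\tau_{n-1}=\Delta\log\kappa+\kappa^2$. By Lemma \ref{lem:tau}(ii) the functions $\Delta\log\tau_j$ satisfy the Toda equations, so $\kappa$ determines $\Delta\log\tau_1$. By Lemma \ref{lem:tau}(iv) it determines $t$.

By \eqref{eq:stress} and \eqref{eq:kappasq}, the function $T-\frac14\partial^2\log\tau_n$ is holomorphic. It tends to zero by \eqref{eq:asymp} and Corollary \ref{cor:gradient}, so it vanishes. Put $J=\bar\psi\,\partial\psi-\psi\,\partial\bar\psi$. Since $\partial\psi\,\partial\bar\psi=(1+\kappa)T$, we obtain
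\[
J^2=(\partial|\psi|^2)^2-4|\psi|^2\,\partial\psi\,\partial\bar\psi=(\partial\kappa)^2-(1-\kappa^2)\,\partial^2\log\tau_n,
\]
which is \eqref{eq:current}. By \eqref{eq:asymp} we have $z^2J^2\to n^2$. So $zJ$ tends to $n$ or to $-n$ at infinity.

Outside a large disc write locally $\psi=|\psi|e^{i\varphi}$. Then $J=2i|\psi|^2\partial\varphi$, and the angular derivative of $\varphi$ is $\Re(zJ)/|\psi|^2$. So the degree equals $\lim zJ=\pm n$. Two solutions with the same modulus and degree therefore have the same $J$ outside a large disc, and their quotient is constant there. By real analyticity they are proportional everywhere.
\end{proof}

Proposition \ref{prop:finite} and Theorems \ref{thm:modulus} and \ref{thm:phase} together prove Theorem \ref{thm:A}.

\section{Construction of new solutions}

By Proposition \ref{prop:gauge} it suffices to construct configurations which are isomorphic to their duals. We obtain them as midpoints of chains whose two ends agree.

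\begin{thm}\label{thm:existence}
For every $n\geq1$ and $t=(t_1,t_3,\dots,t_{2n-1})\in\C^n$ there is a solution with $1-|\psi|^2=\tau_{n-1}/\tau_n$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:tau}(i) and Proposition \ref{prop:terminal}, there is a terminal configuration $\E_{n-1}$ with $H_{n-1}=1/\tau_1$ and $\rho_{n-1}=\Delta\log\tau_1$. We claim that repeated application of the inverse twist produces configurations $\E_{n-j}$, $1\leq j\leq2n-1$, with
\begin{equation}\label{eq:chain}
H_{n-j}=\frac{\tau_{j-1}}{\tau_j},\qquad\rho_{n-j}=\Delta\log\tau_j,\qquad H'_{n-j}=\frac{\tau_{j+1}}{\tau_j}>0 .
\end{equation}
The third formula follows from the first two and Lemma \ref{lem:tau}(ii), so the claim holds for $j=1$. If it holds for some $j<2n-1$, then the inverse twist $\E_{n-j-1}$ exists by Proposition \ref{prop:twist}. By \eqref{eq:twist} it has
\[
H_{n-j-1}=\frac1{H'_{n-j}}=\frac{\tau_j}{\tau_{j+1}},\qquad\rho_{n-j-1}=\rho_{n-j}-\Delta\log H_{n-j-1}=\Delta\log\tau_{j+1}.
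\]
This proves the claim.

Now put $\tilde\E_m=\E_{-m}^\vee$ for $|m|\leq n-1$. By Proposition \ref{prop:twist}, $\tilde\E_{m+1}$ is the twist of $\tilde\E_m$. By \eqref{eq:chain} and Lemma \ref{lem:tau}(v), the configuration $\tilde\E_{n-1}$ has
\[
H=\frac{\tau_{2n}}{\tau_{2n-1}}=\frac1{\tau_1},\qquad\rho=\Delta\log\tau_{2n-1}=\Delta\log\tau_1 .
\]
The last formula in \eqref{eq:twist} shows that it is terminal. Hence $\tilde\E_{n-1}\cong\E_{n-1}$ by Proposition \ref{prop:terminal}. Applying the inverse twist $n-1$ times gives $\E_0^\vee=\tilde\E_0\cong\E_0$. The function $H_0=\tau_{n-1}/\tau_n$ is positive and tends to zero at infinity. So Proposition \ref{prop:gauge} provides the solution.
\end{proof}

With $\psi$ also $\bar\psi$ is a solution, and it has the opposite degree. Together with Theorem \ref{thm:phase} this proves Theorem \ref{thm:B}.

\begin{cor}\label{cor:symmetry}
Let $\psi$ be a vortex of degree $q$ with parameter $t$. Then $|\psi|$ is invariant under the rotation $z\mapsto e^{i\vartheta}z$ if and only if $e^{il\vartheta}t_l=t_l$ for all $l$. In particular:
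\begin{enumerate}[(i)]
\item If $|\psi(-z)|=|\psi(z)|$ for all $z$, then $t=0$ and $\psi(e^{i\vartheta}z)=e^{iq\vartheta}\psi(z)$ for all $\vartheta$.
\item If $q=1$, then $\psi$ equals $z/\sqrt{1+|z|^2}$ up to a translation and a constant phase.
\item If $|q|\geq2$, then $|\psi|$ is radial about some point if and only if $t_3=\dots=t_{2|q|-1}=0$.
\end{enumerate}
\end{cor}
\begin{proof}
A translation changes only $t_1$. The generating function shows that $p_k(e^{i\vartheta}z;t)=e^{ik\vartheta}p_k(z;t')$ with $t'_l=e^{-il\vartheta}t_l$. So the rotation carries the functions $\tau_j$ for $t$ to those for $t'$, and the first statement follows from the uniqueness of $t$. This gives (iii). Since all indices $l$ are odd, it also gives $t=0$ in (i). In that case Theorem \ref{thm:phase} yields $\psi(e^{i\vartheta}z)=\chi(\vartheta)\psi(z)$ for a continuous character $\chi$, which is determined by the degree. For (ii), note that $z/\sqrt{1+|z|^2}$ is a solution of degree one with $\kappa=(1+|z|^2)^{-1}$.
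\end{proof}

\begin{exa}
Let $n=2$ and $t_1=0$. Then
\begin{align*}
\tau_1&=1+|z|^2+\tfrac14|z|^4+\big|\tfrac16z^3+t_3\big|^2,\\
\tau_2&=1+|z|^2+\tfrac12|z|^4+\big|\tfrac13z^3-t_3\big|^2+|z|^2\big|\tfrac1{12}z^3-t_3\big|^2,
\end{align*}
and the vortices of degree $\pm2$ are given, up to translation, by
\[
|\psi|^2=\frac{\tau_2-\tau_1}{\tau_2}=\frac{\big|\tfrac12z^2+\bar z\big(\tfrac1{12}z^3-t_3\big)\big|^2}{\tau_2}.
\]
For $t_3=0$ this is the radial vortex of \cite{BP}. For $t_3\neq0$ there are four zeros. One is the origin, and the other three form an equilateral triangle on the circle $\frac12|z|+\frac1{12}|z|^3=|t_3|$.
\end{exa}

\end{document}
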